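\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\org}{\mathrm{org}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\la}{\mathtt{a}}
\newcommand{\ls}{\mathtt{s}}
\newcommand{\ld}{\mathtt{d}}
\newcommand{\nt}[1]{\mathsf{#1}}
\newcommand{\eow}{{\dashv}}
\newcommand{\decl}[2]{[_{#1}\,#2\,]_{#1}}
\newcommand{\use}[2]{\langle_{#1}\,#2\,\rangle_{#1}}

\begin{document}

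\title{Safety Is a Restriction for Word Languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the safety condition on higher-order grammars, that is, on simply typed $\lambda$-terms with recursion. It is known that safety restricts the trees that can be generated, but not the word languages of order $2$. We prove that there is a grammar of order $3$ whose word language is generated by no safe grammar of any order. Hence the collapse operation increases the power of nondeterministic higher-order pushdown automata, and $3$ is the least order at which it does. We also exhibit a recursion scheme of order $4$ whose B\"ohm tree is an infinite word that no safe scheme generates.
\end{abstract}

\maketitle

\section*{Introduction}

B\"ohm trees describe what a $\lambda$-term computes, and many models of the $\lambda$-calculus see exactly this information. Breuvart, Manzonetto and Ruoppolo~\cite{BMR18} proved that equality of B\"ohm trees is the least theory induced by a relational graph model. Their analysis is quantitative: it records how many times each subterm is used. It settles when two terms have the same meaning in the least such theory. The present paper concerns the complementary question of which meanings a given class of terms can express, and answers it for one class by counting copies of subterms.

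We work with simply typed terms with recursion, presented as \emph{higher-order grammars}. A deterministic grammar, or \emph{recursion scheme}, generates a B\"ohm tree. A nondeterministic grammar over unary letters generates a language of words.

\subsection*{The Safety Problem}
The classical theory of these grammars, due to Maslov~\cite{Mas74} and Damm~\cite{Dam82}, imposes a condition now called \emph{safety}~\cite{KNU02,BO09}. Roughly, a function passed as an argument may not capture a variable of lower order than its own. Safe grammars generate the languages of nondeterministic higher-order pushdown automata~\cite{DG86}. Unrestricted grammars generate those of \emph{collapsible} pushdown automata~\cite{HMOS17}.

Whether safety is a real restriction depends on what is generated. For trees it is: Parys~\cite{Par12,Par20} found a tree of order $2$ that no safe scheme generates. For word languages of order $2$ it is not, by a theorem of Aehlig, de Miranda and Ong~\cite{AMO05}. Parys's example does not help with words, because the language behind it becomes safe once nondeterminism is allowed. To our knowledge, the question for word languages has remained open at every order above $2$; see the discussions in~\cite{AMO05,Ong15,Par20}.

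\subsection*{The Separation Theorem}
We give a grammar of order $3$ whose language is not safe at any order (Theorem~\ref{thm:language}). By~\cite{AMO05}, the order cannot be lowered. The same argument gives a scheme of order $4$ generating an infinite word that no safe scheme generates (Theorem~\ref{thm:word}). In particular, no relational graph model identifies this scheme with a safe one (Corollary~\ref{cor:rgm}).

The words of our language consist of declarations of variables and of uses of these variables. Every use repeats the content of the last declaration with the same name. For one fixed name this constraint is easy to enforce safely. We show that no safe grammar enforces it for all names while producing all the patterns of uses that our grammar produces.

\subsection*{Counting Copies}
A word of a safe language is obtained through a fixed number $m$ of unfoldings $t_0\mapsto t_1\mapsto\dots\mapsto t_m$ of finite trees, followed by the choice of a branch of $t_m$. We trace each use of a variable backwards through these trees. In $t_m$, different uses occupy different places. In $t_0$ this is impossible, since we could then pump one use and leave its declaration unchanged. So at some stage the uses must become shared.

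Our grammar obstructs sharing. It stores a long list of values $v_1,\dots,v_D$. Then, for every value $z$ of a loop, it passes on each pair $(v_j,z)$. Suppose the pairs occupy different places in $t_i$. We show that the different values of $z$ still occupy different places in $t_{i-1}$. If many of the $v_j$ were shared among them, a large complete bipartite graph would have to be drawn in a tree with bounded congestion. Hence most $v_j$ remain unshared in $t_{i-1}$. Each $v_j$ is itself a pair produced by the same construction, so the argument can be repeated until it reaches $t_0$.

\subsection*{Related Works}
The idea of separating safe from unsafe terms through values saved in a deep stack comes from Parys~\cite{Par20}. We use neither his theorem nor his analysis of pushdown runs. The decomposition of safe grammars is due to Damm~\cite{Dam82}; see also~\cite{EV88}. Removing one transducer at a time is the method of the bridge theorems of Engelfriet and Maneth~\cite{EM02}. We follow output positions back to their origins as in~\cite{Boj14}, and the nodes that we retain resemble the productive nodes of Inaba and Maneth~\cite{IM08}. Our flags are modelled on those in Parys's quantitative intersection types~\cite{Par16}. The use of separate witnesses for upper and lower bounds is familiar from regular cost functions~\cite{CL10}.

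Two neighbouring problems are not treated here. Unsafe word languages of order $3$ are context-sensitive~\cite{KIT14}, and equivalence of recursion schemes was recently shown to be undecidable~\cite{XS26}. The results of~\cite{BMR18} are used only in Corollary~\ref{cor:rgm}.

\subsection*{Outline}
Section~\ref{sec:prelim} recalls grammars and transducers. Section~\ref{sec:grammar} defines the separating grammar. Section~\ref{sec:quant} proves the quantitative properties of safe languages that we need. Section~\ref{sec:plays} selects the relevant parts of our words and passes to a limit. Section~\ref{sec:descent} contains the descent from $t_m$ to $t_0$, and Section~\ref{sec:sep} derives the main results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Trees and Flags}
Trees are finite, ordered and labelled in a ranked alphabet, unless stated otherwise. A \emph{branch} is a path from the root to a leaf. Every node counts as an ancestor of itself, and $\dn u$ is the set of nodes having $u$ as an ancestor. The two \emph{sides} of $u$ are $\dn u$ and its complement. We say that $u$ \emph{splits} a set of nodes if this set meets both sides of $u$.

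For a set $Y$ of nodes, $\cl(Y)$ is its closure under lowest common ancestors. A \emph{flag} of $Y$ on a branch $\theta$ is a node of $\theta$ that belongs to $Y$, or has a child $u\notin\theta$ such that $\dn u$ meets $Y$. We write $\Fl(Y,\theta)$ for the set of these flags.

\begin{lemma}\label{lem:flags}
Let $Y$ be a non-empty set of nodes in a tree whose ranks are at most $\rho\ge1$.
\begin{enumerate}[label=(\roman*)]
\item We have $|\cl(Y)|\le 2|Y|$. If every branch contains at most $r$ nodes of $\cl(Y)$, then $|Y|\le(\rho+1)^r$.
\item If $u$ is the $r$-th flag of $Y$ on $\theta$, counted from the bottom, then $|Y\cap\dn u|\ge r$. If $r\ge2$, then $u\in\cl(Y)$. In particular $|\Fl(Y,\theta)|\le|Y|$.
\item Some branch carries at least $\log_{\rho+1}|Y|$ flags of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Under the ancestor order, $\cl(Y)$ is a tree of rank at most $\rho$ in which every node outside $Y$ has at least two children.

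(ii) Each flag accounts for a node of $Y$, either itself or one hanging off the branch at that flag. These nodes are distinct. A flag that is neither in $Y$ nor the lowest flag has two children with nodes of $Y$ below them.

(iii) Always descend to a child $u$ that maximizes $|Y\cap\dn u|$. The number $|Y\cap\dn u|+1$ changes only at flags, where it is divided by at most $\rho+1$.
\end{proof}

We use freely that a set of trees is regular exactly when it is definable in monadic second-order logic (MSO). Sets of nodes are treated as additional labels.

\subsection{Higher-Order Grammars}
Simple types are built from one base type $o$. The order of $o$ is $0$, and the order of $A\to B$ is $\max(\mathrm{ord}(A)+1,\mathrm{ord}(B))$. A \emph{word grammar} has letters of type $o\to o$, an end marker $\eow$ of type $o$, and finitely many typed nonterminals, including a start symbol of type $o$. Its finitely many rules have the form $\nt F\,x_1\cdots x_k\to M$, where $M$ is an applicative term of type $o$. Its \emph{order} is the largest order of a nonterminal. Its language consists of the words $a_1\cdots a_r$ such that the start symbol rewrites to $a_1(\cdots(a_r\,\eow))$. Arguments are passed unevaluated. A \emph{scheme} has one rule for each nonterminal, and may generate an infinite word.

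A grammar is \emph{safe}~\cite{KNU02} if two conditions hold. In every type the arguments come in order of non-increasing order. Moreover, no subterm in argument position contains a parameter whose order is smaller than that of the subterm. A language is \emph{safe} if some safe grammar, of any order, generates it.

\subsection{Tree-Walking Transducers}
A \emph{transducer} $\tau$ has finitely many states, one of them initial. It has one rule for each state, input symbol and child number, the child number of the root being $0$. The rule gives an output symbol, of some rank $k$, and $k$ pairs consisting of a state and a move. A move stays in place, goes to the parent, or goes to a specified child.

A \emph{configuration} on a tree $t$ is a pair of a state and a node of $t$. The rules turn the configurations into a labelled graph. The output $\tau(t)$ is defined if the part of this graph reachable from the initial state at the root has no cycle and no impossible move. It is then the unfolding of that part. So each node $u$ of $\tau(t)$ has a configuration, whose node component is the \emph{origin} $\org(u)$.

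\begin{lemma}\label{lem:transducer}
Let $\tau$ be a transducer and $t'=\tau(t)$.
\begin{enumerate}[label=(\roman*)]
\item Two distinct nodes of $t'$ with the same configuration have equal and disjoint subtrees.
\item If $\org(y)$ and $\org(y')$ lie on different sides of a node $e$ of $t$, then some node of $t'$ whose origin is $e$ or the parent of $e$ is an ancestor of exactly one of $y,y'$.
\item Inverse images of regular tree languages under $\tau$ are regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The configuration determines the subtree, and the reachable graph is acyclic.

(ii) Adjacent nodes have equal or adjacent origins. So some edge on the path from $y$ to $y'$ has $e$ and its parent as the origins of its endpoints. Take the lower endpoint.

(iii) Fix a deterministic bottom-up automaton for the language. An MSO formula on $t$ can say that $\tau(t)$ is defined. It can then label each reachable configuration with the state reached on its unfolding, because this labelling is determined by local conditions.
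\end{proof}

A \emph{choice tree} is a tree over the unary letters, a unary symbol $\iota$, a binary symbol $+$ and the constants $\eow$ and $\bot$. Its \emph{words} are read along the branches that end in $\eow$, ignoring $\iota$ and $+$.

The next theorem is the only fact about safety that we need. It is Damm's decomposition by YIELD mappings~\cite{Dam82,EV88}, together with the fact that these mappings are computed by tree-walking transducers~\cite{EM03}.

\begin{theorem}\label{thm:damm}
Let $L'$ be a safe language. There are a regular tree language $T_0$ and transducers $\tau_1,\dots,\tau_m$ with the following properties. Each $\tau_i$ is defined on all of $T_{i-1}$, where $T_i=\tau_i(T_{i-1})$. The set $T_m$ consists of choice trees, and $L'$ is the set of their words.
\end{theorem}

We recall the construction, since our formulation is adapted to what follows. A safe grammar can be written with Damm's derived types~\cite{dM06}. These are given by $\mathbb D^0=\{o\}$ and
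\[
\mathbb D^{j+1}=\{(A_1,\dots,A_k)\to A\mid k\ge0,\ A_1,\dots,A_k,A\in\mathbb D^j\},
\]
and every application supplies a whole tuple. Merge the rules of each nonterminal using $+$. Then $L'$ is the set of words of the finite approximants of the resulting scheme.

A subterm whose type is in $\mathbb D^1$ contains no parameter of type $o$. So the last tuple of parameters of each rule can be eliminated: replace its $l$-th member by a constant $\mathsf p_l$, and an application $M_0(M_1,\dots,M_k)$ of type $o$ by $\mathsf{comp}(M_0,M_1,\dots,M_k)$. Reading $\mathbb D^1$ as a set of base types, we get a scheme of one level less. The old approximants are recovered from the new ones by
\begin{gather*}
\mathrm Y(f)=f(y_1,\dots,y_k),\qquad \mathrm Y(\mathsf p_l)=y_l,\\
\mathrm Y(\mathsf{comp}(t_0,\dots,t_k))=\mathrm Y(t_0)\{\mathrm Y(t_1)/y_1,\dots,\mathrm Y(t_k)/y_k\}.
\end{gather*}
At level $0$ the approximants form a regular language.

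A transducer evaluates a $\mathsf{comp}$-node by moving to its first child. It fetches $y_l$ by climbing until it enters a $\mathsf{comp}$-node from the first child, and then evaluating child $l+1$. Our transducers emit a symbol at every step, so we let the silent steps emit $\iota$. The next transducer walks through the chains of $\iota$-nodes that this creates.

\subsection{Ultrafilters}
We fix a non-principal ultrafilter on $\nat$ and write $\lim_z$ for the limit along it. The phrase \emph{for almost all $z_1,\dots,z_k$} means: for almost all $z_1$, for almost all $z_2$, and so on, in this order. This defines an ultrafilter on $\nat^k$.

\section{The Separating Grammar}\label{sec:grammar}

\subsection{Declarations and Uses}
The alphabet consists of $\la,\ls,\ld$, a dot, and the four brackets $[$, $]$, $\langle$, $\rangle$. A \emph{name} is a word $\beta\in\{\ls,\ld\}^*$. We write $[_\beta$ for the word formed by the bracket $[$, the name $\beta$ and a dot, and similarly for the other brackets. We call $\decl\beta v$ a \emph{declaration} of $\beta$ and $\use\beta v$ a \emph{use} of $\beta$. In both cases $v$ is the \emph{content}.

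\begin{definition}
A \emph{$\beta$-pair} in a word is a factor $\decl\beta x\;y\;\use\beta{x'}$ such that $x$ contains neither $[_\beta$ nor $]_\beta$, $y$ does not contain $[_\beta$, and $x'$ does not contain $\rangle_\beta$. A word is \emph{correct} if $x=x'$ in all its $\beta$-pairs, for all $\beta$.
\end{definition}

\subsection{The Grammar}
Words are represented by terms of type $W=o\to o$, with concatenation given by composition and the empty word $\varepsilon$ by the identity. Below, $v,z,\alpha,\beta$ have type $W$, and $k,l$ have type $W\to W$. We leave the last argument, of type $o$, implicit.

\begin{definition}\label{def:grammar}
The language $L$ is generated from $\nt G\,\nt P\,\varepsilon\,\eow$ by the rules
\begin{align*}
\nt P\,v&\to v\cdot\nt P\,v\\
\nt G\,k\,\alpha&\to k\,\la\cdot\nt H\,k\,\alpha\,(\alpha\ls)\,(\lambda z.\varepsilon)\\
\nt H\,k\,\alpha\,\beta\,l&\to\nt G\,\bigl(\lambda v.\,\nt H\,k\,\alpha\,(\beta\ls)\,(\lambda z.\,l\,z\cdot\nt B\,k\,\alpha\,v\,z)\bigr)\,(\beta\ld)\cdot\nt C\,l\,\beta\,\varepsilon\\
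\nt C\,l\,\beta\,z&\to l\,z\cdot\nt N\,l\,\beta\,\la\,z\\
\nt N\,l\,\beta\,v\,z&\to\nt B\,(\nt C\,l\,(\beta\ls))\,\beta\,v\,z\cdot\nt N\,l\,\beta\,(v\la)\,z\\
\nt B\,k\,\beta\,v\,z&\to\decl\beta v\cdot k\,(\use\beta v\,z)
\end{align*}
and by a rule with right-hand side $\varepsilon$ for each of $\nt P,\nt G,\nt H,\nt C,\nt N$.
\end{definition}

The abstractions, composition and $\varepsilon$ abbreviate auxiliary nonterminals applied to the free variables. All parameters have order at most $2$, so this is a grammar of order $3$. The arguments substituted for $v,z,\alpha,\beta$ involve no choice, so each denotes a single word.

The call $\nt G\,k\,\alpha$ is a \emph{generator}: it passes a number of values to the continuation $k$. The nonterminal $\nt H$ holds a list $l$ of values. It can run a further generator and add the result to the list, or start a nest of loops. Each loop $\nt N$ declares its name with the contents $\la,\la^2,\dots$ in turn. At the bottom of the nest, $\nt C$ applies $l$ to the uses $z$ of the loop variables. For each stored value $v$, this declares $\alpha$ with content $v$ and calls $k$ on $\use\alpha v\,z$. The essential unsafe term is $\lambda z.\,l\,z\cdot\nt B\,k\,\alpha\,v\,z$, which has order $2$ and captures $v$.

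\begin{lemma}\label{lem:correct}
Every word of $L$ is correct, and each of its uses is the end of a $\beta$-pair.
\end{lemma}

\begin{proof}
A derivation arranges the word as an ordered forest, listed in preorder. Its nodes are the declarations emitted by $\nt B$ and the copies of $v$ emitted by $\nt P$. The nodes below a declaration are those produced by the call of $k$ that follows it. The use created by the rule for $\nt B$ is passed only to this call. So every use occurs below a declaration with the same name and the same content.

Follow a branch of the forest through a call $\nt G\,k\,\alpha$. Either it enters $k$ at once, or for some $D,h\ge0$ it meets, in this order:
\begin{itemize}
\item calls of $\nt G$ with the names $\alpha\ls\ld,\dots,\alpha\ls^D\ld$;
\item declarations of $\alpha\ls^{D+1},\dots,\alpha\ls^{D+h}$;
\item a declaration of $\alpha$, after which it enters $k$.
\end{itemize}
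The branch may end at any point. By induction on the derivation, the names that it declares before entering $k$ begin with $\alpha$ and are pairwise distinct. Hence no declaration lies below another one with the same name.

It follows that the content of a declaration or use of $\beta$ contains no use of $\beta$, and it contains no declaration at all. It also follows that the last declaration of $\beta$ before a use of $\beta$ is the one above that use in the forest.
\end{proof}

\subsection{An Infinite Word}
For $\nt X\in\{\nt P,\nt G,\nt H,\nt C,\nt N\}$, let $\nt X^{(0)}$ be the function that returns $\varepsilon$. Let $\nt X^{(n+1)}$ be defined by the displayed rule for $\nt X$, with each of the five nonterminals $\nt X'$ on the right replaced by $\nt X'^{(n)}$. Put
\[
w_n=\nt G^{(n)}\,\nt P^{(n)}\,\varepsilon\qquad\text{and}\qquad w_\infty=w_0w_1w_2\cdots.
\]

\begin{lemma}\label{lem:winf}
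Each $w_n$ belongs to $L$. The word $w_\infty$ is infinite, all its prefixes are correct, and it is generated by a scheme of order $4$.
\end{lemma}

\begin{proof}
To derive $w_n$, use the erasing rules exactly at recursion depth $n$. For $n\ge1$ the word $w_n$ is non-empty. By Lemma~\ref{lem:correct}, every $\beta$-pair of $w_\infty$ lies within one $w_n$, so the prefixes are correct.

The scheme has a nonterminal $\nt T$ whose five parameters hold the current approximants. Its rule is
\[
\nt T\,x_{\nt P}\,x_{\nt G}\,x_{\nt H}\,x_{\nt C}\,x_{\nt N}\to x_{\nt G}\,x_{\nt P}\,\varepsilon\,(\nt T\,\widehat{\nt P}\,\widehat{\nt G}\,\widehat{\nt H}\,\widehat{\nt C}\,\widehat{\nt N}),
\]
where $\widehat{\nt X}$ is the displayed definition of $\nt X$ with the parameters in place of the five nonterminals. The start symbol applies $\nt T$ to the functions $\nt X^{(0)}$. All parameters have order at most $3$.
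\end{proof}

Both separation results will follow from one statement.

\begin{theorem}\label{thm:main}
Let $L'$ be a language of correct words. Suppose that, for infinitely many $n$, some word of $L'$ has $w_n$ as a factor. Then $L'$ is not safe.
\end{theorem}

In Sections~\ref{sec:quant}--\ref{sec:descent} we assume that such a language $L'$ is safe, and we derive a contradiction. We fix $m$, the sets $T_i$ and the transducers $\tau_i$ given by Theorem~\ref{thm:damm}. Let $\rho\ge1$ bound all ranks, and let $c\ge1$ bound the number of states of each $\tau_i$.

\section{Quantitative Properties of Safe Languages}\label{sec:quant}

\subsection{Pulling Back Correctness}
For a fixed name, correctness says that a use is no longer than its declaration. We transfer this inequality to every level. A set $U$ will bound the declaration from above, and a set $X$ will bound the use from below.

\begin{definition}\label{def:R}
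For a name $\beta$, we define sets $R_m^\beta,\dots,R_0^\beta$ of triples $(t,U,X)$, where $U$ and $X$ are sets of nodes of $t$.
\begin{itemize}
\item We put $(t,U,X)\in R_m^\beta$ if some word of the choice tree $t$ has a $\beta$-pair such that $U$ contains all the letters of the content of the declaration, and $X$ consists of letters of the content of the use. Here letters are identified with nodes of the branch that spells the word.
\item We put $(t,U,X)\in R_{i-1}^\beta$ if $\tau_i(t)$ is defined and there are $(\tau_i(t),U',X')\in R_i^\beta$ and a branch $\theta$ of $\tau_i(t)$ such that
\[
\org(\cl(U'))\subseteq U\qquad\text{and}\qquad X\subseteq\org(\Fl(X',\theta)).
\]
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:regular}
Every $R_i^\beta$ is regular.
\end{lemma}

\begin{proof}
The definition of $R_m^\beta$ is expressible in MSO. Suppose that $R_i^\beta$ is regular. A branch $\theta$ of $\tau_i(t)$ visits each configuration at most once, so it can be encoded by assigning a child number to each configuration. Guess such an encoding, together with a set $\Phi$ of configurations. This is a labelling of $t$ in a finite alphabet.

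An MSO formula on $t$ can say that every configuration in $\Phi$ lies on the encoded branch, and that every node of $X$ occurs in a configuration in $\Phi$. A transducer reading the labelled tree can output $\tau_i(t)$ with three kinds of marks: on the nodes with origin in $U$, on the nodes of $\theta$, and on the nodes with configuration in $\Phi$.

It remains to require that there are $U',X'$ with $(\tau_i(t),U',X')\in R_i^\beta$, such that all nodes of $\cl(U')$ have origin in $U$, and all nodes of $\theta$ with configuration in $\Phi$ are flags of $X'$. This is an MSO property of the marked output. We conclude by Lemma~\ref{lem:transducer}(iii) and closure under projection.
\end{proof}

\begin{lemma}\label{lem:bound}
There is a non-decreasing function $f:\nat\to\nat$ such that $|X|\le f(|U|)$ whenever $t\in T_i$ and $(t,U,X)\in R_i^\beta$.
\end{lemma}

\begin{proof}
At level $m$, correctness gives $|X|\le|U|$. In the second clause of Definition~\ref{def:R} we have $|X|\le|X'|$ by Lemma~\ref{lem:flags}(ii). The nodes on a branch have distinct configurations, so a branch contains at most $c|U|$ nodes of $\cl(U')$. Hence $|U'|\le(\rho+1)^{c|U|}$ by Lemma~\ref{lem:flags}(i). Take for $f$ the $m$-th iterate of $x\mapsto(\rho+1)^{cx}$.
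\end{proof}

For each $\beta$, fix complete deterministic bottom-up automata for $R_1^\beta,\dots,R_m^\beta$ and for $\{(t,U,X)\in R_0^\beta\mid t\in T_0\}$. Let $C_\beta$ bound their numbers of states. It is essential that $C_\beta$ depends only on $\beta$ and on the fixed decomposition of $L'$.

\subsection{Footprints and Traces}\label{ssec:traces}
Consider trees $t_0\in T_0$ and $t_i=\tau_i(t_{i-1})$, a branch of $t_m$ spelling a word of $L'$, and an occurrence of $w_n$ in this word. We identify the letters of $w_n$ with nodes of $t_m$.

Let $\Delta$ be an occurrence of a declaration in $w_n$, and let $|\Delta|$ be the length of its content. Its \emph{footprints} are defined by letting $U_m(\Delta)$ be the set of letters of its content, and
\[
U_{i-1}(\Delta)=\org(\cl(U_i(\Delta))).
\]
Thus $|U_i(\Delta)|\le2^m|\Delta|$.

A \emph{block} is an occurrence $b$ of a word $\la^z$ as the content of a use. It is \emph{bound to} $\Delta$ if it lies inside some use that forms a $\beta$-pair with $\Delta$. Since uses are nested, a block may be bound to several declarations.

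We choose the \emph{traces} of $b$ as follows. Let $X_m(b)$ be the set of its letters. Given $X_i(b)$, choose a branch with the largest possible number $r$ of flags of $X_i(b)$. Let $F_i(b)$ consist of the highest $\lfloor r/2\rfloor$ of these flags, and put
\[
X_{i-1}(b)=\org(F_i(b)).
\]
By Lemma~\ref{lem:flags}, we have $F_i(b)\subseteq\cl(X_i(b))$, and each node of $F_i(b)$ has at least $|F_i(b)|$ nodes of $X_i(b)$ below it. Also $|F_i(b)|/c\le|X_{i-1}(b)|\le|X_i(b)|$, because $F_i(b)$ lies on one branch.

By Lemma~\ref{lem:flags}(iii), there is therefore a non-decreasing unbounded function $\gamma:\nat\to\nat$, depending only on $\rho,c,m$, such that all the sets $X_i(b)$ and $F_i(b)$ have at least $\gamma(|b|)$ elements. An integer $z\ge1$ is \emph{admissible} if $\gamma(z)\ge1$. All but finitely many integers are admissible, and we only consider blocks of admissible length.

A node $u$ of $t_i$ \emph{dominates} $b$ if $|X_i(b)\cap\dn u|\ge\gamma(|b|)$. By downward induction on $i$, if $b$ is bound to a declaration $\Delta$ of $\beta$, then
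\begin{equation}\label{eq:witness}
(t_i,U_i(\Delta),X_i(b))\in R_i^\beta .
\end{equation}

\begin{lemma}[Crossing]\label{lem:cross}
Let $i\ge1$. Suppose that a node of $X_{i-1}(b)$ and a node of $X_{i-1}(b')$ lie on different sides of a node $e$ of $t_{i-1}$. Then some node of $t_i$, whose origin is $e$ or its parent, splits $X_i(b)\cup X_i(b')$ and dominates $b$ or $b'$.
\end{lemma}

\begin{proof}
The two nodes are the origins of some $y\in F_i(b)$ and $y'\in F_i(b')$. Lemma~\ref{lem:transducer}(ii) gives a node $u$ with the required origin that is an ancestor of exactly one of them, say of $y$. Then $u$ dominates $b$, and in particular $\dn u$ meets $X_i(b)$. Since $y'\in\cl(X_i(b'))$ and $y'\notin\dn u$, the set $X_i(b')$ is not contained in $\dn u$.
\end{proof}

\subsection{Exchange and Pumping}
The next lemma limits the number of very different values that one configuration can serve.

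\begin{lemma}[Exchange]\label{lem:exchange}
Let $i\ge1$. For $0\le k\le C_\beta$, let $\Delta_k$ be a declaration of $\beta$, let $b_k$ be a block bound to $\Delta_k$, and let $u_k$ be a node of $t_i$ that dominates $b_k$. Suppose that all the $u_k$ have the same configuration, and that $U_i(\Delta_k)\cap\dn u_k=\emptyset$ for every $k$. Then
\[
\gamma(|b_l|)\le f(2^m|\Delta_k|)\qquad\text{for some }k<l.
\]
\end{lemma}

\begin{proof}
Run the automaton for $R_i^\beta$ on each triple $(t_i,U_i(\Delta_k),X_i(b_k))$, and record its state at $u_k$. Two of these states coincide, say for $k<l$. The subtrees at $u_k$ and $u_l$ are equal. In the $k$-th triple, replace the marks below $u_k$ by the marks that the $l$-th triple has below $u_l$.

The result $(t_i,U,X)$ is accepted, by~\eqref{eq:witness}. Its tree is still $t_i\in T_i$. We have $U=U_i(\Delta_k)$, because neither subtree carried a mark of the first kind, and $|X|\ge\gamma(|b_l|)$. Now apply Lemma~\ref{lem:bound}.
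\end{proof}

\begin{lemma}[Pumping]\label{lem:pump}
Let $b$ be bound to a declaration $\Delta$ of $\beta$, and suppose that $\gamma(|b|)\ge(\rho+1)^{2C_\beta+4}$. Then some node of $\cl(U_0(\Delta))$ splits $X_0(b)$.
\end{lemma}

\begin{proof}
Write $U=U_0(\Delta)$ and $X=X_0(b)$, and suppose that no node of $\cl(U)$ splits $X$. Choose a branch on which $X$ has flags $y_1,\dots,y_r$, from top to bottom, with $r\ge2C_\beta+4$. Every node of this branch from $y_2$ to $y_r$ splits $X$, so it is not in $\cl(U)$. By Lemma~\ref{lem:flags}(ii), this segment contains at most one flag of $U$.

Hence some subsegment contains $C_\beta+1$ flags of $X$ and no flag of $U$. The automaton for level $0$ has the same state at two of these flags. The context between them contains a node of $X$ and no node of $U$. Iterating it gives triples in $R_0^\beta$, with trees in $T_0$, in which $|U|$ is constant and $|X|$ is unbounded. This contradicts Lemma~\ref{lem:bound}.
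\end{proof}

\section{Plays and Limit Trees}\label{sec:plays}

We now single out the branches of the forest of $w_n$ on which generators are nested to a fixed depth and lists have prescribed lengths.

\subsection{Plays}
Put $h=m+1$. We define the \emph{addresses} of depth $\delta$ and the numbers $D_\delta$ together, for $0\le\delta\le m$. The only address of depth $0$ is the empty name. For $\delta<m$, put
\begin{equation}\label{eq:D}
D_\delta=4c(\rho+1)(m+1)\cdot\max\{C_\alpha\mid\alpha\text{ is an address of depth }\delta\}.
\end{equation}
The addresses of depth $\delta+1$ are the names $\alpha\ls^k\ld$, where $\alpha$ has depth $\delta$ and $1\le k\le D_\delta$. Finally, $D_m=1$. There is no circularity, since the addresses of depth $\delta$ depend only on $D_0,\dots,D_{\delta-1}$.

\begin{definition}
There is one \emph{play} of depth $m+1$, the empty one. For $\delta\le m$ and $D=D_\delta$, a play of depth $\delta$ is a tuple
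\[
\xi=(\xi_1,\dots,\xi_D,\vec z,j),
\]
where the $\xi_k$ are plays of depth $\delta+1$, $\vec z=(z_1,\dots,z_h)$ consists of admissible integers, and $1\le j\le D$.
\end{definition}

A play describes a passage through a call $\nt G\,k\,\alpha$. The empty play returns the value $\la$ at once. The play $\xi$ above runs $D$ generators according to $\xi_1,\dots,\xi_D$, takes the iterations $z_1,\dots,z_h$ of $h$ nested loops, and takes the $j$-th entry of the list. It returns
\[
\val(\xi)=\use\alpha{\val(\xi_j)}\;\use{\beta_h}{\la^{z_h}}\cdots\use{\beta_1}{\la^{z_1}},\qquad\text{where }\beta_q=\alpha\ls^{D+q}.
\]

We also need to say where a play takes place. There is one \emph{call} of depth $0$, the initial call of $\nt G$. Suppose that $I$ is a call of depth $\delta<m$ with address $\alpha$, and that $\xi_1,\dots,\xi_{k-1}$ are plays of depth $\delta+1$, with $k\le D_\delta$. Then $I\cdot(\xi_1,\dots,\xi_{k-1})$ is a call of depth $\delta+1$ with address $\alpha\ls^k\ld$. It is the $k$-th generator started by $I$, after the first $k-1$ have followed the given plays. From now on, every play of depth at most $m$ is placed at a call of the same depth.

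A \emph{site} is a tuple $\sigma=(I,\xi_1,\dots,\xi_D)$ consisting of a call $I$ of depth $\delta$ and $D=D_\delta$ plays of depth $\delta+1$. We write $(\sigma,\vec z,j)$ for the play $(\xi_1,\dots,\xi_D,\vec z,j)$ placed at $I$. If $\delta<m$, this play \emph{selects} the play $\xi_j$ placed at $I\cdot(\xi_1,\dots,\xi_{j-1})$. A play \emph{depends on} itself and on every play reached from it by repeated selection.

For all large $n$, the following data determine occurrences in $w_n$.
\begin{itemize}
\item A site $\sigma$ and integers $z_1,\dots,z_q$ determine the \emph{loop declaration} $\Delta(\sigma,z_1,\dots,z_q)$. Its name $\beta_q$ depends only on $\sigma$ and $q$, and its content is $\la^{z_q}$.
\item A play $(\sigma,\vec z,j)$ determines the \emph{entry declaration} $\Delta(\sigma,\vec z,j)$. Its name is the address of the call, and its content is $\val(\xi_j)$.
\item A play of depth $0$ and an integer $r\ge1$ determine a \emph{print}, namely the $r$-th copy of the value of this play emitted by $\nt P$.
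\end{itemize}

A \emph{print of $\xi$} is a print whose play of depth $0$ depends on $\xi$. Every print $\pi$ of $\xi=(\sigma,\vec z,j)$ contains a distinguished copy of $\val(\xi)$. In this copy, the block $\la^{z_q}$ is denoted by $b_q^\sigma(\pi)$ and is bound to $\Delta(\sigma,z_1,\dots,z_q)$. All blocks in the part $\val(\xi_j)$ are bound to the entry declaration $\Delta(\sigma,\vec z,j)$, as well as to their own loop declarations.

From now on, declarations are these loop and entry declarations, and blocks are the blocks $b_q^\sigma(\pi)$. For a print $\pi$ of $\xi$, we put
\[
X_i(\xi,\pi)=\bigcup\{X_i(b)\mid b\text{ is a block in the copy of }\val(\xi)\text{ in }\pi\}.
\]

\subsection{Means}
We define the \emph{mean} of a bounded function $\varphi$ on plays by induction, starting from the single empty play:
\[
\Ex_\xi\,\varphi(\xi)=\Ex_{\xi_1}\cdots\Ex_{\xi_D}\lim_{z_1}\cdots\lim_{z_h}\frac1D\sum_{j=1}^D\varphi(\xi_1,\dots,\xi_D,\vec z,j).
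\]
The mean is linear and monotone. For a set $\Xi$ of plays, $\Ex(\Xi)$ is the mean of its indicator function. For any bound, the plays all of whose loop integers exceed this bound form a set of mean $1$.

A site $(I,\xi_1,\dots,\xi_D)$ is \emph{sparse} if, whenever $j<j'$, every loop integer $z$ occurring in $\xi_{j'}$ satisfies
\[
\gamma(z)>f(2^m|\val(\xi_j)|).
\]
The mean over $\xi_{j'}$ is taken with $\xi_j$ fixed. So, for each call $I$, the sparse sites have mean $1$ with respect to $\Ex_{\xi_1}\cdots\Ex_{\xi_D}$.

\subsection{Passing to the Limit}
For each of the infinitely many $n$ in the hypothesis of Theorem~\ref{thm:main}, choose trees $t_0^n,\dots,t_m^n$, a branch, an occurrence of $w_n$ and traces as in Section~\ref{ssec:traces}. Fix a non-principal ultrafilter on these $n$. From now on, $t_i$ denotes the ultraproduct of the trees $t_i^n$.

Children, ancestors, lowest common ancestors, origins and configurations are defined componentwise. By \L o\'s's theorem, any finite collection of first-order facts about the $t_i$ holds in the $t_i^n$ for almost all $n$, and conversely.

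Every declaration and every block is present for all large $n$, and the sizes of its footprints or traces are bounded independently of $n$. Hence $U_i(\Delta)$ and $X_i(b)$ are \emph{finite} subsets of $t_i$. Lemmas~\ref{lem:transducer}(i), \ref{lem:cross}, \ref{lem:exchange} and~\ref{lem:pump} concern finitely many such sets, and they remain true in the limit. The benefit of the limit is that a finite footprint can meet only finitely many members of a family of disjoint subtrees.

\begin{lemma}[Recurrence]\label{lem:rec}
Let $i\ge1$, let $g$ be a configuration of $\tau_i$ on $t_{i-1}$, and let $\Delta_0,\dots,\Delta_{C_\beta}$ be declarations of $\beta$. Suppose that, for each $k$, infinitely many nodes with configuration $g$ dominate some block that is bound to $\Delta_k$ and has length at least $n_k$. Then $\gamma(n_l)\le f(2^m|\Delta_k|)$ for some $k<l$.
\end{lemma}

\begin{proof}
The nodes with configuration $g$ have pairwise disjoint subtrees, and $U_i(\Delta_k)$ is finite. So one of the nodes given for $\Delta_k$ has no element of $U_i(\Delta_k)$ below it. Apply Lemma~\ref{lem:exchange}.
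\end{proof}

For a loop declaration $\Delta$ and a node $e$ of $t_{i-1}$, let $Z(\Delta,e)$ be the set of nodes of $t_i$ that have origin $e$ or the parent of $e$, and that dominate some block bound to $\Delta$.

\begin{corollary}\label{cor:finite}
Fix $i\ge1$, a node $e$ of $t_{i-1}$, a site $\sigma$, and $z_1,\dots,z_{q-1}$. Then the set $Z(\Delta(\sigma,z_1,\dots,z_q),e)$ is finite for all but finitely many $z_q$.
\end{corollary}

\begin{proof}
At most $2c$ configurations are involved. If the claim fails, one of them contributes infinitely many nodes for infinitely many $z_q$. All the declarations concerned have the same name $\beta$. Among these values of $z_q$, choose $n_0,\dots,n_{C_\beta}$ such that $\gamma(n_l)>f(2^mn_k)$ whenever $k<l$. This contradicts Lemma~\ref{lem:rec}.
\end{proof}

\section{The Descent}\label{sec:descent}

\subsection{Localizations}
For a set $\Xi$ of plays, a site $\sigma$ and a tuple $\vec z$, let $\Xi(\sigma,\vec z)$ be the set of those $\xi\in\Xi$ that depend on $(\sigma,\vec z,j)$ for some $j$.

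\begin{definition}\label{def:loc}
Let $0\le i\le m$. A \emph{localization at level $i$} consists of a call $I$ of depth $m-i$, a set $\Xi$ of plays placed at $I$ with $\Ex(\Xi)\ge\frac{i+1}{m+1}$, and an ultrafilter $\cU_\xi$ on the prints of each $\xi\in\Xi$. Two conditions must hold.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} For every $\xi\in\Xi$ and every node $u$ of $t_i$, one side of $u$ contains $X_i(\xi,\pi)$ for $\cU_\xi$-almost all $\pi$. We say that $\xi$ \emph{lies on} this side.
\item\label{L2} For every site $\sigma$, all $z_1,\dots,z_i$ and every node $u$ of $t_i$, the following holds for almost all $z_{i+1},\dots,z_h$: all the plays in $\Xi(\sigma,\vec z)$ lie on the same side of $u$.
\end{enumerate}
\end{definition}

Condition~\ref{L1} says that the parts of a printed value stay together, in a place that varies with the print. Condition~\ref{L2} says the same of the entries of one traversal of a list. Each step of the descent uses up one level of nested generators and one of the $h$ nested loops.

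\begin{lemma}\label{lem:top}
There is a localization at level $m$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the set of all plays of depth $0$. Let $\cU_\xi$ be the fixed ultrafilter on the repetition number of the print. All the sets $X_m(b)$ lie on the chosen branch of $t_m$, and $\dn u$ meets this branch in a final segment, possibly empty. So $u$ splits at most one member of any family of disjoint factors of the word.

The prints of $\xi$ are disjoint factors, which gives~\ref{L1}. The prints of the plays in $\Xi(\sigma,\vec z)$ lie below $\Delta(\sigma,z_1,\dots,z_h)$ in the forest. For fixed $z_1,\dots,z_m$ and different values of $z_h=z_{m+1}$, these parts of the forest are disjoint factors. This gives~\ref{L2}.
\end{proof}

\begin{lemma}\label{lem:bottom}
There is no localization at level $0$.
\end{lemma}

\begin{proof}
Suppose that there is one, and let $\beta$ be the name of the first loop of its call. Since $\Ex(\Xi)>0$, there is $\xi=(\sigma,\vec z,j)\in\Xi$ with $\gamma(z_1)\ge(\rho+1)^{2C_\beta+4}$. The set $\cl(U_0(\Delta(\sigma,z_1)))$ is finite. By~\ref{L1}, there is a print $\pi$ of $\xi$ such that no node of this set splits $X_0(\xi,\pi)$. This contradicts Lemma~\ref{lem:pump} for the block $b_1^\sigma(\pi)$.
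\end{proof}

\subsection{Loop Variables Stay Together}
For the rest of this section, fix a localization $(I,\Xi,(\cU_\xi)_\xi)$ at a level $i\ge1$. Let $\alpha$ be the address of $I$, and let $D=D_{m-i}$.

\begin{lemma}\label{lem:loop}
Fix a site $\sigma$, an index $1\le q\le i$, integers $z_1,\dots,z_{q-1}$ and a node $e$ of $t_{i-1}$. For almost all $z_q,\dots,z_h$, there is a side $\omega$ of $e$ such that, for every $\xi\in\Xi(\sigma,\vec z)$ and $\cU_\xi$-almost all $\pi$:
\begin{enumerate}[label=(\roman*)]
\item no node of $Z(\Delta(\sigma,z_1,\dots,z_q),e)$ splits $X_i(\xi,\pi)$;
\item $X_{i-1}(b_q^\sigma(\pi))\subseteq\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:finite}, the set $Z=Z(\Delta(\sigma,z_1,\dots,z_q),e)$ is finite for almost all $z_q$. Fix such a value. Since $q\le i$, condition~\ref{L2} shows that, for almost all $z_{q+1},\dots,z_h$, each $u\in Z$ has a side $\omega_u$ on which all the plays of $\Xi(\sigma,\vec z)$ lie. Fix these integers too.

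Call a print $\pi$ of $\xi\in\Xi(\sigma,\vec z)$ \emph{tame} if $X_i(\xi,\pi)\subseteq\omega_u$ for all $u\in Z$. For each $\xi$, almost all prints are tame, and tame prints satisfy~(i).

Let $b,b'$ be the blocks $b_q^\sigma$ of two tame prints. The prints may be equal, and they may belong to different plays. No node of $Z$ splits $X_i(b)\cup X_i(b')$, and both blocks are bound to $\Delta(\sigma,z_1,\dots,z_q)$. By Lemma~\ref{lem:cross}, the non-empty sets $X_{i-1}(b)$ and $X_{i-1}(b')$ are contained in the same side of $e$. This gives~(ii).
\end{proof}

\subsection{Few Entries Are Shared}
Let $\sigma=(I,\xi_1,\dots,\xi_D)$ be a site of the call $I$. Put
\[
J(\sigma)=\{j\mid(\sigma,\vec z,j)\in\Xi\text{ for almost all }\vec z\}.
\]
Every print of $(\sigma,\vec z,j)$ is a print of the selected play $\xi_j$. So, for $j\in J(\sigma)$, we can define an ultrafilter $\cV_{\sigma,j}$ on the prints of $\xi_j$. A property holds for $\cV_{\sigma,j}$-almost all $\pi$ if, for almost all $\vec z$, it holds for $\cU_{(\sigma,\vec z,j)}$-almost all $\pi$.

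We say that $j\in J(\sigma)$ is \emph{shared} if some node of $t_{i-1}$ splits $X_{i-1}(\xi_j,\pi)$ for $\cV_{\sigma,j}$-almost all $\pi$. The following lemma is the heart of the proof.

\begin{lemma}\label{lem:few}
If $\sigma$ is sparse, then at most $2c(\rho+1)C_\alpha$ indices are shared.
\end{lemma}

\begin{proof}
We may assume that some index is shared. For each shared $j$, choose a node $e_j$ of $t_{i-1}$ witnessing this. Write $b_1(\pi)$ for $b_1^\sigma(\pi)$.

Apply Lemma~\ref{lem:loop} with $q=1$. For each node $e$ of $t_{i-1}$, one side $\omega(e)$ is obtained for almost all $\vec z$. Thus, for every $j\in J(\sigma)$,
\begin{equation}\label{eq:omega}
X_{i-1}(b_1(\pi))\subseteq\omega(e)\qquad\text{for $\cV_{\sigma,j}$-almost all }\pi.
\end{equation}
Let $\bar\omega(e)$ be the other side of $e$.

\smallskip
\emph{Step 1: there is a set $E$ of at most $\rho+1$ nodes such that each $\bar\omega(e_j)$ is contained in $\bar\omega(e)$ for some $e\in E$.}

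Let $K$ be the closure under lowest common ancestors of the set consisting of the root and the nodes $e_j$. This set is finite, so by~\eqref{eq:omega} some node $x$ belongs to $\omega(e)$ for all $e\in K$. Let $e^*$ be the lowest ancestor of $x$ in $K$. Let $E$ consist of $e^*$ and the highest nodes of $K$ strictly below $e^*$. There is at most one of the latter under each child of $e^*$, and none of them is an ancestor of $x$.

If $e_j$ is an ancestor of $x$, then $\dn e^*\subseteq\dn e_j$, and so $\bar\omega(e_j)\subseteq\bar\omega(e^*)$. Otherwise $\bar\omega(e_j)=\dn e_j$. This set is either disjoint from $\dn e^*$, and so contained in $\bar\omega(e^*)$, or contained in $\dn e=\bar\omega(e)$ for some $e\in E\setminus\{e^*\}$.

\smallskip
Let $\Gamma$ be the set of configurations whose node is in $E$ or is the parent of a node in $E$. Then $|\Gamma|\le2c(\rho+1)$.

By the definition of $\cV_{\sigma,j}$, by~\eqref{eq:omega} and by Lemma~\ref{lem:loop}(i), we can fix one tuple $\vec z$ with the following property. For every shared $j$, the play $\eta_j=(\sigma,\vec z,j)$ belongs to $\Xi$, and $\cU_{\eta_j}$-almost all $\pi$ satisfy:
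\begin{enumerate}[label=(\alph*)]
\item $e_j$ splits $X_{i-1}(\xi_j,\pi)$;
\item $X_{i-1}(b_1(\pi))\subseteq\omega(e)$ for all $e\in E$;
\item for all $e\in E$, no node of $Z(\Delta(\sigma,z_1),e)$ splits $X_i(\eta_j,\pi)$.
\end{enumerate}

\smallskip
\emph{Step 2: for every shared $j$ there is $g_j\in\Gamma$ such that infinitely many nodes with configuration $g_j$ dominate a block in the part $\val(\xi_j)$ of a print of $\eta_j$.}

Take $\pi$ satisfying (a)--(c). By (a) and Step~1, there are a block $b$ in the part $\val(\xi_j)$ of $\pi$ and a node $e\in E$ such that $X_{i-1}(b)$ meets $\bar\omega(e)$. By (b) and Lemma~\ref{lem:cross}, there is a node $u_\pi$, whose origin is $e$ or its parent, that splits $X_i(\eta_j,\pi)$ and dominates $b$ or $b_1(\pi)$. By (c), it does not dominate $b_1(\pi)$. So it dominates $b$.

Since $\Gamma$ is finite, the nodes $u_\pi$ have the same configuration $g_j$ for almost all $\pi$. If they took only finitely many values on this set of prints, one node would split $X_i(\eta_j,\pi)$ for almost all $\pi$. This is excluded by~\ref{L1}.

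\smallskip
\emph{Step 3: counting.}
Suppose that more than $2c(\rho+1)C_\alpha$ indices are shared. Then $C_\alpha+1$ of them have the same configuration $g_j$. The blocks found in Step~2 are bound to the entry declaration $\Delta(\sigma,\vec z,j)$. This declaration has the name $\alpha$ for every $j$, and its content is $\val(\xi_j)$.

Let $n_j$ be the least loop integer in $\xi_j$. Lemma~\ref{lem:rec} gives $j<j'$ such that $\gamma(n_{j'})\le f(2^m|\val(\xi_j)|)$. This contradicts the sparseness of $\sigma$.
\end{proof}

\subsection{Going Down One Level}

\begin{proposition}\label{prop:step}
If there is a localization at level $i\ge1$, then there is one at level $i-1$.
\end{proposition}

\begin{proof}
Call an index $j$ \emph{good} for a site $\sigma=(I,\xi_1,\dots,\xi_D)$ if $j\in J(\sigma)$ and $j$ is not shared. By the definition of the mean,
\[
\Ex(\Xi)=\Ex_{\xi_1}\cdots\Ex_{\xi_D}\frac{|J(\sigma)|}{D}.
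\]
Sparse sites have mean $1$. By Lemma~\ref{lem:few} and~\eqref{eq:D}, the proportion of shared indices at such a site is at most $\frac1{2(m+1)}$. Hence there is an index $k$ such that
\[
\Ex_{\xi_1}\cdots\Ex_{\xi_D}\,[k\text{ is good for }\sigma]\ \ge\ \frac{i+1}{m+1}-\frac1{2(m+1)},
\]
where the brackets denote the indicator function. We can therefore fix $\xi_1,\dots,\xi_{k-1}$ such that
\[
\Ex_{\xi_k}\cdots\Ex_{\xi_D}\,[k\text{ is good for }\sigma]\ \ge\ \frac{i}{m+1}.
\]

Put $I'=I\cdot(\xi_1,\dots,\xi_{k-1})$. Let $\Xi'$ be the set of plays $\xi_k$, placed at $I'$, for which there are $\xi_{k+1},\dots,\xi_D$ making $k$ good. Then $\Ex(\Xi')\ge\frac i{m+1}$. For each $\xi'\in\Xi'$ choose one such site $\sigma(\xi')$, and put $\cU'_{\xi'}=\cV_{\sigma(\xi'),k}$.

Condition~\ref{L1} holds at level $i-1$ because $k$ is not shared.

For~\ref{L2}, fix a site $\sigma'$, integers $z_1,\dots,z_{i-1}$ and a node $e$ of $t_{i-1}$. If the depth of $\sigma'$ is smaller than that of $I'$, then $\Xi'(\sigma',\vec z)$ is empty and there is nothing to prove. Otherwise apply Lemma~\ref{lem:loop} to $\sigma'$ with $q=i$. For almost all $z_i,\dots,z_h$, it gives a side $\omega$ of $e$.

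Let $\xi'\in\Xi'(\sigma',\vec z)$. For almost all $\vec y$, the play $\xi=(\sigma(\xi'),\vec y,k)$ belongs to $\Xi$. It selects $\xi'$, so it belongs to $\Xi(\sigma',\vec z)$. Hence $X_{i-1}(b_i^{\sigma'}(\pi))\subseteq\omega$ for $\cU_\xi$-almost all $\pi$. By the definition of $\cU'_{\xi'}$, the same inclusion holds for $\cU'_{\xi'}$-almost all $\pi$. The set $X_{i-1}(b_i^{\sigma'}(\pi))$ is a non-empty subset of $X_{i-1}(\xi',\pi)$, so $\xi'$ lies on the side $\omega$. As $\omega$ does not depend on $\xi'$, this proves~\ref{L2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $L'$ were safe, Lemma~\ref{lem:top} and $m$ applications of Proposition~\ref{prop:step} would give a localization at level $0$. This contradicts Lemma~\ref{lem:bottom}.
\end{proof}

\section{The Separation Theorem}\label{sec:sep}

\begin{theorem}\label{thm:language}
The language $L$ is generated by a grammar of order $3$, and by no safe grammar of any order.
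\end{theorem}

\begin{proof}
Its words are correct by Lemma~\ref{lem:correct}, and it contains every $w_n$ by Lemma~\ref{lem:winf}. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}
For $n\in\nat$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item every word language of order at most $n$ has a safe grammar of order at most $n$;
\item every word language of order at most $n$ is safe;
\item every language of a nondeterministic collapsible pushdown automaton of order $n$ is accepted by a nondeterministic higher-order pushdown automaton of some order;
\item $n\le2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iv) by Theorem~\ref{thm:language}. Grammars of order at most $1$ are safe, and the case $n=2$ of (i) is the theorem of~\cite{AMO05}. So (iv) implies (i). The equivalence of (ii) and (iii) follows from the characterizations by automata in~\cite{DG86,HMOS17}.
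\end{proof}

\begin{theorem}\label{thm:word}
The infinite word $w_\infty$ is generated by a scheme of order $4$, and by no safe scheme of any order.
\end{theorem}

\begin{proof}
The first claim is Lemma~\ref{lem:winf}. Suppose that a safe scheme generates $w_\infty$. Replace each letter $a$ in its rules by a new nonterminal $\nt A_a$, with the rules $\nt A_a\,x\to a\,x$ and $\nt A_a\,x\to\eow$. The resulting grammar is safe and generates the finite prefixes of $w_\infty$. These are correct, and every $w_n$ is a factor of one of them. This contradicts Theorem~\ref{thm:main}.
\end{proof}

A scheme can be read as an untyped $\lambda$-term, with its terminals as free variables and its recursion expressed by a fixed point combinator. The B\"ohm tree of this term is the word generated by the scheme.

\begin{corollary}\label{cor:rgm}
Let $M$ be the $\lambda$-term of the scheme for $w_\infty$, and let $N$ be the $\lambda$-term of a safe word scheme. Then $M$ and $N$ are distinct in every consistent sensible $\lambda$-theory. In particular, they have different interpretations in every relational graph model.
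\end{corollary}

\begin{proof}
Every consistent sensible $\lambda$-theory is contained in $\mathcal H^*$. Two terms are equal in $\mathcal H^*$ only if their B\"ohm trees have a common infinite $\eta$-expansion~\cite[Thms.~16.2.6 and~19.2.9]{Bar84}. For B\"ohm trees that are words, this forces the same letter at every position, contrary to Theorem~\ref{thm:word}. The theory of a relational graph model is consistent and sensible~\cite{BMR18}.
\end{proof}

\section{Conclusions}

We have shown that safety restricts word languages from order $3$ on, and that no increase of the order compensates for it. The same holds for infinite words from order $4$ on. The proof uses safety only through the decomposition of Theorem~\ref{thm:damm}. It therefore applies to every language obtained from a regular tree language by deterministic tree-walking transducers followed by the choice of a branch.

Two questions are left open by our argument.

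\begin{problem}
Is there an infinite word generated by a scheme of order $3$ and by no safe scheme? We use order $4$ only to enumerate the approximants of the grammar.
\end{problem}

\begin{problem}
Is $L$ the output language of a composition of nondeterministic macro tree transducers? Our proof allows choices in the input tree and in the final branch, but not at the intermediate levels.
\end{problem}

\end{document}
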